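\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Ds}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dv}{\mathop{\rm div}}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Coro}[Th]{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Prop}[Lemma]{Proposition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{On the two-point problem for ideal fluids in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a compact Riemannian surface with boundary and a smooth area preserving diffeomorphism of it, isotopic to the identity, which no classical solution of the Euler equation can reach. Hence the $L^2$ exponential map of two-dimensional hydrodynamics need not be onto, and shortest paths need not exist. For a Euclidean domain we show that a homotopy class of paths can fail to contain a solution.
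\end{abstract}

\section{Introduction}

The subject of this paper is the set of configurations that an ideal fluid can reach on a compact oriented Riemannian surface $(M,g)$ with area form $\mu$. The velocity $w$ of the fluid obeys the Euler equation
\begin{equation}\label{euler}
\partial_tw+\nabla_ww=-\nabla p,\qquad \dv w=0,\qquad w\text{ tangent to }\partial M .
\end{equation}
We call a solution \emph{classical} if $w\in C^1([0,T]\times M)$, and we denote its flow by $\eta_t$, $\eta_0=\id$. Arnold \cite{A} interpreted these flows as geodesics of the $L^2$ metric on the group of area preserving diffeomorphisms. Ebin and Marsden \cite{EM} showed that on the group $\Ds^s_\mu(M)$ of such diffeomorphisms of class $H^s$, $s>2$, the exponential map $\exp:w|_{t=0}\mapsto\eta_1$ is smooth and covers a neighborhood of $\id$.

\medskip

In two dimensions geodesics exist for all time. In analogy with the Hopf--Rinow theorem, the \emph{two-point problem} asks whether every element of the identity component of $\Ds^s_\mu(M)$ is joined to $\id$ by a geodesic, and whether it is joined to $\id$ by a shortest one -- see \cite{AK}, \cite{KMS}, \cite{S05}. Shnirelman \cite{S85} proved that shortest paths need not exist in dimension three. His argument uses the third dimension, and it does not exclude geodesics which are not minimizing. On closed surfaces the exponential map is Fredholm of index zero \cite{EMP}, and Shnirelman \cite{S05} has studied it with a view to degree theory. For recent work on a Hopf--Rinow criterion see \cite{DHM}. To our knowledge both questions have remained open in dimension two. We answer them in the negative. In Section \ref{sec3} we prove the following

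\begin{Th}\label{thm1}
Let $M$ be the closed disc with two holes. There are a $C^\infty$ Riemannian metric on $M$ and a $C^\infty$ area preserving diffeomorphism $\xi$ of $M$, supported in a disc in the interior of $M$, such that no classical solution of \eqref{euler} satisfies $\eta_T=\xi$, for any $T>0$.
\end{Th}

\begin{Coro}\label{cor1}
For this surface and any $s>2$, the map $\xi$ lies in the identity component of $\Ds^s_\mu(M)$ but not in the image of $\exp$. The action $\frac12\int_0^1\|\dot\eta_t\|_{L^2}^2\,dt$ does not attain its infimum on the $C^1$-paths in $\Ds^s_\mu(M)$ from $\id$ to $\xi$.
\end{Coro}

\begin{Rem}
The map $\xi$ is reached by a stationary weak solution, which is continuous on $M$ and smooth except at one point. Its vorticity is in $L^p$ exactly for $p<2$. Thus a smooth metric and smooth endpoints can force a singularity on the path between them.
\end{Rem}

The metric in Theorem \ref{thm1} is not flat. The singularity, however, is not caused by curvature. In Section \ref{sec4} we prove

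\begin{Th}\label{thm2}
For any integer $s>2$ there are a simply connected compact domain $M\subseteq\R^2$ with real analytic boundary and an area preserving $C^s$-diffeomorphism $\xi$ of $M$, without fixed points on $\partial M$, with the following property. There is no classical solution of \eqref{euler} for the Euclidean metric with $\eta_T=\xi$ whose net effect on $\partial M$ is to move the points counterclockwise by less than one full turn.
\end{Th}

\begin{Rem}
The condition on the boundary singles out one homotopy class of paths from $\id$ to $\xi$. We make no claim about the other classes, and the holes in Theorem \ref{thm1} serve to eliminate them. Surjectivity of $\exp$ for Euclidean domains and for closed surfaces is not decided here.
\end{Rem}

In our construction, as in the work of Inci, Kappeler and Topalov \cite{IKT}, regularity of a composition is bought from the outer map at a fixed rate. The rate is found from Taylor's formula, the chain rule and division by the Jacobian. In \cite{IKT} the Jacobian is bounded away from zero. Here it vanishes at one point, and the price is order of vanishing: three orders for each derivative (Lemma \ref{chart}). We conjugate a rotation by such a degenerate chart. The metric and the half turn come out smooth, while the path leading to the half turn does not. A uniqueness argument then shows that any classical solution with the same endpoint would coincide with this path near the singular point.

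\medskip

Several ingredients have known sources. The uniqueness argument is modeled on Pohozaev's identity \cite{P} and on its use by Knops and Stuart \cite{KS} in elasticity. Estimating the action particle by particle with Wirtinger's inequality goes back to Brenier \cite{B89}; see \cite{BFS} for the half turn of the disc. The Calabi invariant was used to bound the $L^2$ length by Eliashberg and Ratiu \cite{ER}. Stationary flows whose particles all have the same period are studied in \cite{DMSY}. The form of the degenerate chart is suggested by the kinetic description of hydrostatic flows \cite{Z}, \cite{B99}.

\section{Flows with a prescribed endpoint}\label{sec2}

In this section we reduce both theorems to an inequality for loops (Proposition \ref{reduction}). By rescaling time we may assume throughout that $T=\pi$.

\subsection{Preliminaries}

We use coordinates $z=(\alpha,\beta)=(r\cos\theta,r\sin\theta)$, called \emph{labels}, and set
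\[
I:=r^4/4,\qquad \{f_1,f_2\}:=\partial_\alpha f_1\,\partial_\beta f_2-\partial_\beta f_1\,\partial_\alpha f_2 .
\]
By $S^m$ we denote the smooth functions on a punctured neighborhood of $z=0$ whose derivatives of order $j$ are $O(r^{m-j})$ for every $j\ge0$. A function lying in all $S^m$ is called \emph{flat}. We write $w^\flat=g(w,\cdot)$, and $L_X$ is the Lie derivative.

\begin{Def}\label{vortex}
Let $(M,g)$ be a compact Riemannian surface diffeomorphic to a planar domain. A \emph{singular vortex} on $M$ consists of the following data.
\begin{itemize}
\item[(V1)] A closed disc $U$, equal to $M$ or contained in its interior, and labels $z$ mapping $U$ homeomorphically onto a disc centered at $0$. Away from the point $o=z^{-1}(0)$ they are smooth coordinates with $\mu=dI\wedge d\theta$. Near $o$ one has $C^{-1}r^4|dz|^2\le g\le C|dz|^2$.
\item[(V2)] A continuous vector field $u$, equal to $\Omega(r)\partial_\theta$ on $U\setminus\{o\}$ and to zero outside $U$. It is smooth away from $o$ and satisfies $|\nabla u|\le Cr^{-2}$ and $du^\flat=d(\Gamma(r)d\theta)$, where $\Omega-1$ and $\Gamma-r^2/2$ are in $S^6$. If $U\ne M$, then $\Omega$ and $\Gamma$ vanish near $\partial U$.
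\item[(V3)] A $C^1$ vector field $X$ on $M$, smooth away from $o$ and pointing outward along $\partial M$, with $\dv X=1$ and $X=I\partial_I=\frac14r\partial_r$ on $U$. The field $(X\Omega)\partial_\theta$ is also $C^1$ on $M$.
\end{itemize}
\end{Def}

Let $\varphi_t$ be the flow of $u$, which is $(r,\theta)\mapsto(r,\theta+t\Omega)$ on $U$. The vorticity of $u$ is $\Gamma':=d\Gamma/dI\sim r^{-2}$. Hence $u$ is not $C^1$ near $o$. On $M\setminus\{o\}$ we introduce
\[
\lambda:=i_X\mu,\qquad \sigma:=(\Gamma+X\Gamma)\,d\theta,\qquad k_t:=(1+L_X)\varphi_t^*g ,
\]
where $\sigma=0$ outside $U$. Note that $\lambda=I\,d\theta$ on $U$. For $b\in\R$ and a $C^1$-loop $\zeta:[0,\pi]\to M\setminus\{o\}$, $\zeta(\pi)=\zeta(0)$, define
\[
\W_b(\zeta):=\int_0^\pi\Big(\tfrac12k_t(\dot\zeta,\dot\zeta)+\sigma(\dot\zeta)-\tfrac32b\,\lambda(\dot\zeta)\Big)dt .
\]

\subsection{An identity of Pohozaev type}

\begin{Prop}\label{reduction}
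Assume that there are $b\in\R$ and $c',r_1>0$ such that all loops $\zeta$ as above satisfy
\begin{equation}\label{coercive}
\W_b(\zeta)\ge c'\int_{\{t\,:\,r(\zeta(t))<r_1\}}r^4\,|dz(\dot\zeta)|^2\,dt .
\end{equation}
Then there is no classical solution with $\eta_\pi=\varphi_\pi$ for which the loops
\[
\zeta_x(t):=\varphi_t^{-1}(\eta_t(x)),\qquad x\in\partial M,
\]
are contractible in $\partial M$.
\end{Prop}

\begin{proof}
Assume that $w$ is such a solution and put $v:=w-u$. Write $dw^\flat=\omega\mu$. By Kelvin's theorem $\omega_t\circ\eta_t=\omega_0$, and the circulations $\oint_{C_j}w^\flat$ along the components $C_0,C_1,\dots$ of $\partial M$ do not depend on $t$.

As $M$ is planar, there are stream functions with $i_w\mu=-d\psi$ and $i_u\mu=-dh$. The function $H:=\psi-h$ takes a constant value $H_j(t)$ on $C_j$, and we normalize $H_0=0$. Let $X_t,\lambda_t,\sigma_t$ be the push-forwards of $X,\lambda,\sigma$ by $\varphi_t$. Then $X_t=X+t(X\Omega)\partial_\theta$ is $C^1$ and has divergence one. Moreover $\lambda_t=i_{X_t}\mu$, $\lambda_t(v)=X_tH$ and $\partial_t\lambda_t=d(h-X_th)$.

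\smallskip
\emph{Step 1.} Cartan's formula gives $\frac d{dt}\eta_t^*\lambda_t=d\big((X_tH-H)\circ\eta_t\big)$. Since $\eta_\pi^*\lambda_\pi=\varphi_\pi^*\lambda_\pi=\lambda_0$, the function
\[
S:=\int_0^\pi(X_tH-H)\circ\eta_t\,dt
\]
is constant on $M$. For $x\in C_j$ we have $S(x)=\int_{\zeta_x}\lambda-\int_0^\pi H_j\,dt$. The first term is zero because $\zeta_x$ is contractible in $C_j$. As $H_0=0$, we conclude that
\begin{equation}\label{S0}
S\equiv0\qquad\text{and}\qquad\int_0^\pi H_j\,dt=0\quad\text{for all }j .
\end{equation}

\emph{Step 2.} Integrate $S$ against $\mu$. Using $\int_M(X_tH+H)\mu=\sum_jH_j\oint_{C_j}\lambda$ and \eqref{S0}, we get
\begin{equation}\label{calabi}
\int_0^\pi\!\!\int_M\lambda_t(v)\,\mu\,dt=0 .
\end{equation}

\emph{Step 3.} Integrate $S$ against $\omega_0\mu$. This yields
\begin{equation}\label{weighted}
\int_0^\pi\!\!\int_M\omega\,(X_tH-H)\,\mu\,dt=0 .
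\end{equation}
The following integrations by parts are carried out on $M\setminus\{r<\varepsilon\}$. By (V1) and (V2) all integrands are integrable near $o$, and the terms on $\{r=\varepsilon\}$ tend to zero with $\varepsilon$. First,
\[
-\int_M\omega H\,\mu=\int_M\big(g(v,v)+u^\flat(v)\big)\mu-\sum_jH_j\oint_{C_j}w^\flat ,
\]
and by \eqref{S0} the last sum disappears after integration in $t$. Next,
\[
\omega X_tH=dw^\flat(X_t,v)=dv^\flat(X_t,v)+\Gamma'\lambda_t(v),
\]
\[
dv^\flat(X_t,v)=\tfrac12X_t\,g(v,v)-v\,g(v,X_t)+\tfrac12(L_{X_t}g)(v,v).
\]
As $v$ is divergence free and tangent to $\partial M$, the integral of the last line equals
\[
\frac12\int_M(L_{X_t}g-g)(v,v)\,\mu+\frac12\oint_{\partial M}g(v,v)\,\lambda .
\]
The boundary term is nonnegative by (V3). Finally, the forms $u^\flat+\Gamma'\lambda_t$ and $\sigma_t$ have the same differential $(2\Gamma'+I\Gamma'')\mu$. Either both vanish near $\partial M$, or $U=M$ and $H$ vanishes on $\partial M$. Since $i_v\mu=-dH$, their values on $v$ therefore have the same integral over $M$. Hence \eqref{weighted} and \eqref{calabi} imply
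\begin{equation}\label{pohozaev}
\int_0^\pi\!\!\int_M\Big(\tfrac12(g+L_{X_t}g)(v,v)+\sigma_t(v)-\tfrac32b\,\lambda_t(v)\Big)\mu\,dt\le0 .
\end{equation}

\emph{Step 4.} The points $x$ whose trajectory meets $o$ lie on the $C^1$-curve $t\mapsto\eta_t^{-1}(o)$, a null set. For all other $x$, the path $\zeta_x(t)=\varphi_t^{-1}(\eta_t(x))$ is a $C^1$-loop in $M\setminus\{o\}$ with $d\varphi_t(\dot\zeta_x)=v\circ\eta_t(x)$. As $\varphi_t^*(g+L_{X_t}g)=k_t$, inequality \eqref{pohozaev} reads
\[
\int_M\W_b(\zeta_x)\,\mu(x)\le0 .
\]
By \eqref{coercive} it follows that $v=0$ on $\{r<r_1\}$. Thus $u=w$ is $C^1$ near $o$, a contradiction.
\end{proof}

\subsection{Inequalities for plane loops}

For Lipschitz functions $\Theta_1,\Theta_2$ of period $\pi$, Wirtinger's inequality gives
\begin{equation}\label{iso}
\Big|\int_0^\pi\Theta_1\dot\Theta_2\,dt\Big|\le\tfrac12\|\dot\Theta_1\|_{L^2(0,\pi)}\|\dot\Theta_2\|_{L^2(0,\pi)} .
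\end{equation}
We also need the following refinement, which is proved in Appendix \ref{appA}. The term of order four in $r$ creates room for errors in an inequality that is otherwise sharp.

\begin{Lemma}\label{wirtinger}
There is an absolute constant $c_0\in(0,1)$ with the following property. Let $b\ge0$ and $R>0$ with $bR^2\le c_0$. Let $\gamma\in C^3((0,3R])$ satisfy $|\gamma^{(j)}(r)|\le c_0b\,r^{4-j}$ for $0\le j\le3$. Then for any Lipschitz loop $Z=re^{i\theta}:[0,\pi]\to\{|Z|\le R\}\subseteq\mathbb C$,
\[
\int_0^\pi\Big(\tfrac12(1-c_0br^2)\big(\mathrm{Re}\,e^{it}\dot Z\big)^2+\big(\tfrac12r^2-\tfrac b4r^4+\gamma(r)\big)\dot\theta\Big)dt\ge0 .
\]
Here $r^2\dot\theta$ stands for $\mathrm{Im}(\bar Z\dot Z)$.
\end{Lemma}

\section{A disc with two holes}\label{sec3}

In this section we prove Theorem \ref{thm1}. We first construct the chart at the singular point and then the metric. Afterwards we verify \eqref{coercive}. In Subsection \ref{subchart} a dot denotes $\partial_\theta=\alpha\partial_\beta-\beta\partial_\alpha$.

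\subsection{The degenerate chart}\label{subchart}

\begin{Lemma}\label{formal}
There are formal power series $x=\sum_{j\ge0}x_{4j+1}$ and $y=\sum_{j\ge0}y_{4j+3}$ in $(\alpha,\beta)$, where the index is the degree of homogeneity, such that
\[
x_1=\alpha,\qquad y_3=\alpha^2\beta+\beta^3/3,\qquad\{x,y\}=r^2,\qquad\{\dot x,x\}+\{\dot y,y\}=1 .
\]
The series $x$ is odd in $\alpha$ and even in $\beta$. The series $y$ is even in $\alpha$ and odd in $\beta$.
\end{Lemma}

\begin{proof}
Both equations hold to lowest order. Assume that $x_{4i+1}$ and $y_{4i+3}$ have been found for $i<j$. The part of degree $4j$ of the last equation prescribes
\[
\mathcal Lx_{4j+1}:=\{\dot x_{4j+1},\alpha\}-\{\beta,x_{4j+1}\}
\]
as a known polynomial, even in both variables. One computes
\[
\mathcal L(\alpha^l\beta^m)=l(m+2)\,\alpha^{l-1}\beta^m-m(m-1)\,\alpha^{l+1}\beta^{m-2}.
\]
For $l$ odd and $m$ even this is a triangular system with nonzero diagonal. It determines $x_{4j+1}$. The part of degree $4j+2$ of $\{x,y\}=r^2$ then prescribes $\partial_\beta y_{4j+3}$ as a polynomial which is even in both variables. We take its primitive which is odd in $\beta$.
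\end{proof}

\begin{Lemma}\label{chart}
Let $\Pi=(x,y)$ with $x-\alpha\in S^5$ and $y-y_3\in S^7$, and set $\Pi(0)=0$.
\begin{itemize}
\item[(i)] Near $0$ the map $\Pi$ is a homeomorphism onto a neighborhood of $0$, and a diffeomorphism away from $0$. Moreover $C^{-1}r^4|dz|^2\le dx^2+dy^2\le C|dz|^2$.
\item[(ii)] If $f\in S^m$, the derivatives of order $j$ of $f\circ\Pi^{-1}$ are $O(r^{m-3j})$. In particular $f\circ\Pi^{-1}$ extends to a $C^j$-function if $m>3j$. Flat functions and flat tensors are smooth in the coordinates $(x,y)$.
\item[(iii)] In the coordinates $(x,y)$ the field $X=\frac14r\partial_r$ is $C^1$, and $\partial_\theta$ is continuous with first derivatives $O(r^{-2})$.
\end{itemize}
\end{Lemma}

\begin{proof}
We have $\{x,y\}-r^2\in S^6$. In the local $C^1$-coordinates $(x,\beta)$ the derivative of $y$ with respect to $\beta$ is $\{x,y\}/\partial_\alpha x$, which is positive away from $0$. Hence $\Pi$ is injective, and it is open by invariance of domain. The bounds in (i) follow from the size of the Jacobian.

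By Cramer's rule the entries of $(d\Pi)^{-1}$ are in $S^{-2}$. Thus $\partial_x$ and $\partial_y$ map $S^m$ to $S^{m-3}$, which gives (ii). Finally, (iii) follows from (ii), since $Xx-\frac14x\in S^5$, $Xy-\frac34y\in S^7$ and $\dot x,\dot y\in S^1$.
\end{proof}

By Lemma \ref{formal}, the formal one-form $\dot x\,dx+\dot y\,dy+\beta\,d\alpha$ is closed. It is odd under each of the two reflections. Hence
\begin{equation}\label{F}
\dot x\,dx+\dot y\,dy=-\beta\,d\alpha+d(\alpha\beta F),
\end{equation}
where the series $F$ is even in both variables and contains only the degrees $4,8,\dots$. Evaluating \eqref{F} on $\partial_\beta$ at $\beta=0$ gives $F(\alpha,0)=(\partial_\beta y)^2(\alpha,0)=\alpha^4+\cdots$. So the quartic part of $F-r^4$ is divisible by $\beta^2$.

Using Borel's lemma and symmetrizing, we choose smooth functions $x,y,F$ with these Taylor series and these parities. From now on we use $\Pi=(x,y)$ as the chart at the origin of the label plane. Note that $\Pi(-z)=-\Pi(z)$.

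\subsection{The metric}\label{submetric}

We fix three smooth functions of a variable $\tau\ge0$.
\begin{itemize}
\item $e$ is concave and nondecreasing, with $e=\tau$ for $\tau\le\frac12$ and $e=1$ for $\tau\ge2$. Thus $\tau e'\le e\le\min(\tau,1)$.
\item $\rho_0$ is nondecreasing, equal to $0$ for $\tau\le3$ and to $1$ for $\tau\ge\tau_*$. We take $\tau_*$ so large that $\Omega:=1-\rho_0^4$ can be chosen with $|\tau\,d\Omega/d\tau|\le\frac18$.
\item $0\le\rho_-\le\frac14$, with $\rho_-=\frac14$ on $\{\Omega\le\frac1{16},\ \tau\le\tau_*\}$. It vanishes where $\Omega\ge\frac12$ and for $\tau\ge\tau_*+1$.
\end{itemize}
There will be three small constants $c$, $b$, $r_1$, chosen in this order. We put $\tau:=cr^2$, $U:=\{\tau\le\tau_*+1\}$ and $X:=\frac14r\partial_r$. Then $X\tau=\tau/2$ and $-\frac1{16}\le X\Omega\le0$. Let $\chi(r)=\chi_0(r/r_1)$. Here $\chi_0$ is smooth and nonincreasing, equal to $1$ near $0$ and to $0$ on $[1,\infty)$, and it varies so slowly that $|X\chi|\le c^2$.

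\medskip
\emph{The disc $U$.} Define
\begin{equation}\label{Ups}
\Upsilon:=-\beta\,d\alpha+\tfrac12(1-\chi)e^2r^2\,d\theta+d(\alpha\beta E),\qquad E:=\chi F+\tfrac12(1-\chi)e^2,
\end{equation}
\begin{equation}\label{g}
A:=\Upsilon(\partial_\theta),\qquad g:=\frac{\Upsilon^2+dI^2}{A},\qquad u:=\Omega\,\partial_\theta .
\end{equation}
We shall see in \eqref{Ainner} and \eqref{Amid} that $A\ge C^{-1}r^6$. So $g$ is a metric on $U\setminus\{0\}$. Its area form is $dI\wedge d\theta$, and $u^\flat=\Omega\Upsilon$. For $\tau\ge2$ we have $\Upsilon=r^2d\theta$ and $g=r^2d\theta^2+r^4dr^2$. Since $\Omega=1$ for $\tau\le3$, it follows that on all of $U\setminus\{0\}$
\begin{equation}\label{Gamma}
du^\flat=d(\Gamma d\theta),\qquad\Gamma=\tfrac12\Omega r^2\big(1+(1-\chi)e^2\big).
\end{equation}

For any two functions $f_1,f_2$ with $df_1\wedge df_2=j\,dI\wedge d\theta$, Lagrange's identity gives
\begin{equation}\label{lagrange}
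\big((\partial_\theta f_1)^2+(\partial_\theta f_2)^2\big)(df_1^2+df_2^2)=\big(\partial_\theta f_1\,df_1+\partial_\theta f_2\,df_2\big)^2+j^2dI^2 .
\end{equation}
Apply this to $x$ and $y$. Then $j-1$ is flat, and near $0$ the form $\Upsilon$ agrees with \eqref{F} up to a flat term. As $A\ge C^{-1}r^6$, the tensor $g-dx^2-dy^2$ is flat. By Lemma \ref{chart}, $g$ is a smooth metric in the chart $\Pi$.

\medskip
\emph{The rest of $M$.} Near $\partial U$ the metric is $A\,d\theta^2+dI^2/A$ with $A=2\sqrt I$, and $I>1$ there. We continue $A$ as a function of $I$ with $\frac12\le XA/A\le2$, in such a way that $A=2I$ for $I\ge I_*$. Then
\[
(1+L_X)g=(A+XA)\,d\theta^2+(3-XA/A)\,dI^2/A>0 .
\]
For $I\ge I_*$ the metric is Euclidean with radius $\sqrt{2I}$, and $X$ is half the position vector.

To attach the holes, choose a smooth function $f$ on $[0,1]$ with $-\frac14\le f'\le\frac12$, equal to $p_1/2$ for $p_1\le\frac14$ and to $(1-p_1)/4$ near $p_1=1$. On the Euclidean rectangle $[0,1]\times[-d,d]$ with coordinates $(p_1,p_2)$ put
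\[
X:=\big(f(p_1),\,(1-f'(p_1))p_2\big).
\]
This field has divergence one and points outward along the long sides. The matrix of $(1+L_X)g$ has diagonal entries at least $\frac12$ and off-diagonal entries $O(d)$. We fix $d<\frac14$ so small that it is positive definite.

Form the cross consisting of this rectangle and its rotations by multiples of $\pi/2$. In the square $[-\frac14,\frac14]^2$ all four fields are given by $\frac12(p_1,p_2)$. We round off the four inner corners inside this square, keeping $X$ pointing outward. Near the end of each arm $X$ is linear and diagonal. We can therefore glue the right arm to the upper one, and the left arm to the lower one, by orientation preserving isometries that respect $X$. The result is a disc with two holes.

Multiply its metric by a large constant and replace the central Euclidean disc of radius $\sqrt{2I_*}$ by the disc $\{I\le I_*\}$ constructed above. This defines $(M,g)$ and $X$. By construction and by Lemma \ref{chart}, conditions (V1)--(V3) hold, and
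\begin{equation}\label{outer}
(1+L_X)g>0\quad\text{on the closure of }M\setminus U .
\end{equation}
The data on $M':=M\setminus\{\tau<2\}$ do not depend on $r_1$.

\subsection{Lower bounds for $k_t$}

For $\tau\le3$ the map $\varphi_t$ is the rotation of the labels by the angle $t$. In this region it therefore suffices to estimate $k_0=(1+L_X)g$. We shall use that
\begin{equation}\label{radial}
(1+L_X)(f\,dI^2)=(3f+Xf)\,dI^2 .
\end{equation}

\begin{Lemma}\label{inner}
There is a constant $C$, depending on $c$ and $\chi_0$ but not on $r_1$, such that for small $r_1$
\[
k_0\ge\tfrac32(1-Cr^4)\,d\alpha^2+\tfrac12c^2r^4|dz|^2\qquad\text{on }\{0<r\le r_1\}.
\]
\end{Lemma}

\begin{proof}
In this proof $f=O(G)$ means $|f|+|Xf|\le CG$ with $C$ independent of $r_1$. We have $e=cr^2$. Put $\kappa:=\chi+(1-\chi)c^2$, so that $c^2\le\kappa\le1$ and $-c^2\le X\kappa\le0$.

The function $E$ in \eqref{Ups} is even in $\beta$ and belongs to $S^4$ uniformly in $r_1$. Hence $\beta\partial_\beta E=O(\beta^2r^2)$. Also $F=r^4+O(\beta^2r^2+r^8)$. It follows that $\Upsilon=-P\beta\,d\alpha+Q\alpha\,d\beta$ with
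\[
P=1+O(r^4),\qquad Q=\tfrac12(1-\chi)e^2+E+\beta\partial_\beta E=\kappa r^4+O(\beta^2r^2+r^8).
\]
Consequently
\begin{equation}\label{Ainner}
A=P\beta^2+Q\alpha^2=(\beta^2+\kappa r^6)\big(1+O(r^4)\big),
\end{equation}
and $XA/A\le\frac32+Cr^4\le2$.

Write $g=g'+(1-\kappa)\,dI^2/A$ with $g':=(\Upsilon^2+\kappa\,dI^2)/A$. By \eqref{radial}, the second summand contributes
\[
\big((3-XA/A)(1-\kappa)-X\kappa\big)\,dI^2/A\ge0
\]
to $k_0$. A direct computation gives
\[
g'=P\,d\alpha^2+Q\,d\beta^2+\frac{\kappa r^4-PQ}{A}\,(\alpha\,d\alpha+\beta\,d\beta)^2 ,
\]
and the quotient is $O(r^2)$ by \eqref{Ainner}. Hence $g'_{\alpha\alpha}=1+O(r^4)$ and $g'_{\alpha\beta}=O(r^4)$. Furthermore
\[
g'_{\beta\beta}-\kappa r^4=\frac{Q\alpha^2(Q-\kappa r^4)+\kappa r^4\beta^2(1-P)}{A}=O(r^8).
\]
On these components $1+L_X$ acts as $\frac32+X$. Thus the $\alpha\alpha$-component of $(1+L_X)g'$ is at least $\frac32-Cr^4$, and its $\alpha\beta$-component is bounded by $Cr^4$. Its $\beta\beta$-component is at least $(\frac52\kappa+X\kappa)r^4-Cr^8\ge c^2r^4$. The claim follows from the Cauchy--Schwarz inequality.
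\end{proof}

For the next two lemmas we introduce some functions of $r$. Put
\[
\rho_+:=\big(\Omega+\tfrac23X\Omega+\rho_-^2\big)^{1/2},\qquad\rho:=(1-\rho_+^2)^{1/2},\qquad r_\pm:=\rho_\pm r .
\]
The radicand of $\rho_+$ is positive for $\tau\le\tau_*$, and $\rho_+=\rho_-$ for $\tau\ge\tau_*$. So $\rho_+$ is smooth. By the choice of $\rho_-$,
\begin{equation}\label{rhos}
\rho_-^2\le\tfrac18\rho_0^4,\qquad1-\rho_+^2\ge\rho_0^4-\rho_-^2\ge\tfrac78\rho_0^4 .
\end{equation}
The function $\rho$ is Lipschitz, being the square root of a nonnegative function with bounded second derivative. For $\tau\le3$ we have $r_+=r$ and $r_-=\rho=0$. Outside $U$ we set $\rho_\pm=r_\pm=0$ and $\rho=1$.

Let $\delta$ be a fixed smooth function of $r/r_1$, equal to $0$ for $r\le r_1$ and to $\pi/2$ for $r\ge2r_1$. Define
\[
m:=\frac14+\frac{\tau e'}{2e},\qquad a:=\sqrt{1+2m}\;e\,r_+\sin\delta .
\]
Then $a=0$ for $r\le r_1$, and $a^2=\frac32r_+^2$ for $\tau\ge2$.

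\begin{Lemma}\label{middle}
If $c$ is small, then $k_0\ge\frac32d\alpha^2+\big(d(a\sin\theta)\big)^2$ on $\{r\ge r_1,\ \tau\le3\}$.
\end{Lemma}

\begin{proof}
In this proof the constants $C$ are independent of $c$ and $r_1$. Put $\Xi:=e\beta$. Since $\chi=0$, we have $\Upsilon=\partial_\theta\alpha\,d\alpha+\partial_\theta\Xi\,d\Xi$ and
\begin{equation}\label{Amid}
A=\beta^2+e^2\alpha^2\le r^2,\qquad XA/A\le\tfrac32 .
\end{equation}
By \eqref{lagrange},
\[
g=d\alpha^2+d\Xi^2+\frac{1-j^2}{A}\,dI^2,\qquad j=c\,\big(e/\tau+2e'\sin^2\theta\big).
\]
As $|j|+|Xj|\le Cc$, formula \eqref{radial} shows that for small $c$ the last summand contributes at least $dI^2/A\ge r^4dr^2$ to $k_0$. The first summand contributes $\frac32d\alpha^2$.

For the second summand note that $X\Xi=m\Xi$. With $\tilde\Xi:=\sqrt{1+2m}\,\Xi$ we get
\[
(1+L_X)\,d\Xi^2=d\tilde\Xi^2-\frac{\Xi^2}{1+2m}\,dm^2,
\]
\[
d\tilde\Xi^2=\big(d(\tilde\Xi\sin\delta)\big)^2+\big(d(\tilde\Xi\cos\delta)\big)^2-\tilde\Xi^2d\delta^2 .
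\]
Here $\tilde\Xi\sin\delta=a\sin\theta$. Since $\Xi^2\le c^2r^6$ and $dm^2+d\delta^2\le C\,dr^2/r^2$, the two negative terms are bounded by $Cc^2r^4dr^2$. For small $c$ they are absorbed by $r^4dr^2$.
\end{proof}

\begin{Lemma}\label{slow}
If $c$ is small, there is $c_1>0$, independent of $r_1$, such that on $M\setminus\{\tau<3\}$ and for $0\le t\le\pi$
\[
k_t\ge\tfrac32|d(r_+e^{i\theta})|^2+\tfrac32|d(r_-e^{i\theta})|^2+c_1(\rho^2g+d\rho^2).
\]
\end{Lemma}

\begin{proof}
Outside $U$ this is \eqref{outer}. In $U$ we have $\varphi_t^*g=r^2(d\theta+t\,d\Omega)^2+r^4dr^2$, and so
\[
k_t=\tfrac32r^2(d\theta+t\,d\Omega)^2+2tr^2(d\theta+t\,d\Omega)\,d(X\Omega)+\tfrac52r^4dr^2 .
\]
With constants $C$ independent of $c$ one has $|r\partial_r\Omega|+|r\partial_rX\Omega|\le C\rho_0^2$. Therefore
\[
k_t\ge\tfrac32\big(1-\tfrac12\rho_0^4\big)r^2d\theta^2+\big(\tfrac52r^4-C\big)dr^2 .
\]
Furthermore $|d(r_\pm e^{i\theta})|^2\le\rho_\pm^2r^2d\theta^2+C\,dr^2$. By \eqref{rhos},
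\[
1-\tfrac12\rho_0^4-\rho_+^2-\rho_-^2\ge\rho^2-\tfrac58\rho_0^4\ge\tfrac27\rho^2 .
\]
As $r^4\ge9/c^2$, for small $c$ the difference between $k_t$ and the first two terms in the claim is at least $\frac37\rho^2r^2d\theta^2+r^4dr^2$. Since $\rho$ is a Lipschitz function of $r$, this proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Fix $c$ so small that Lemmas \ref{middle} and \ref{slow} apply.

\begin{Prop}\label{main}
If $b>0$ is small, and $r_1$ is small depending on $b$, then \eqref{coercive} holds.
\end{Prop}

\begin{proof}
Take $r_1$ so small that the constant of Lemma \ref{inner} satisfies $Cr_1^2\le c_0b$. Lemmas \ref{inner}, \ref{middle} and \ref{slow} together give, on $M\setminus\{o\}$,
\begin{align}
k_t\ge{}&\tfrac32(1-c_0br_+^2)\big(d(r_+\cos(\theta+t))\big)^2+\big(d(a\sin(\theta+t))\big)^2\nonumber\\
&+\tfrac32|d(r_-e^{i\theta})|^2+c_1(\rho^2g+d\rho^2)+\tfrac12c^2r^4\mathbf 1_{\{r<r_1\}}|dz|^2 .\label{ksplit}
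\end{align}

We split the one-form in $\W_b$ in the same way. For $\tau\le3$ define $\gamma(r)$ by
\[
\Gamma+X\Gamma=\tfrac34r^2+\tfrac12a^2+\tfrac32\gamma(r).
\]
By \eqref{Gamma} and the identity $(1+X)(e^2r^2)=(1+2m)e^2r^2$, the function $\gamma$ vanishes for $r\ge2r_1$ and near $0$. We extend it by zero. It satisfies $|\gamma^{(j)}(r)|\le Cr^{6-j}$ for $j\le3$, with $C$ independent of $r_1$. For $\tau\ge3$ we have $\Gamma+X\Gamma=\frac32(r_+^2-r_-^2)$. Hence on $M\setminus\{o\}$
\begin{equation}\label{ssplit}
\sigma-\tfrac32b\lambda=\tfrac32\big(\tfrac12r_+^2-\tfrac b4r_+^4+\gamma(r_+)\big)d\theta+\tfrac12a^2d\theta-\tfrac32r_-^2d\theta+\rho^2\sigma' .
\end{equation}
The last term vanishes outside $M'$, and on $M'$
\[
\sigma':=-\tfrac32\Big(b(1+\rho_+^2)\lambda+\rho^{-2}\gamma(r_+)\,d\theta\Big).
\]
At points of $M'$ where $\gamma(r_+)\ne0$ we have $\rho_+\le\frac12$. So the Lipschitz norm of $\sigma'$ on $M'$ is at most $C(b+r_1^5)$, with $C$ independent of $b$ and $r_1$.

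Let $\zeta$ be a loop. We pair each of the first four terms of \eqref{ksplit} with the corresponding term of \eqref{ssplit}, and we claim that each pair makes a nonnegative contribution to $\W_b(\zeta)$.

For the first pair this is Lemma \ref{wirtinger}, applied to $Z=r_+e^{i\theta}$ evaluated along $\zeta$, with $R^2=(\tau_*+1)/c$. Its hypotheses hold if $bR^2\le c_0$ and $r_1^2/b$ is small. For the second pair it is Lemma \ref{wirtinger} with $b=0$, applied to $Z=-ia\,e^{i\theta}$. For the third pair it follows from \eqref{iso}, applied to the real and imaginary parts of $r_-e^{i\theta}$.

For the fourth pair fix an embedding $(h_1,\dots,h_n)$ of $M'$ into $\R^n$. Write $\sigma'=\sum f_l\,dh_l$, where the $f_l$ have Lipschitz norm at most $C(b+r_1^5)$. Then
\[
\rho^2f_l\,dh_l=(\rho f_l)\,d(\rho h_l)-(\rho f_lh_l)\,d\rho .
\]
The functions $\rho f_l$, $\rho h_l$ and $\rho f_lh_l$ extend by zero to $M$. Hence \eqref{iso} gives
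\[
\Big|\int_\zeta\rho^2\sigma'\Big|\le C(b+r_1^5)\int_0^\pi\Big(\rho^2g(\dot\zeta,\dot\zeta)+\big(\tfrac d{dt}\rho(\zeta)\big)^2\Big)dt .
\]
It suffices to have $C(b+r_1^5)\le c_1/2$. This proves the claim, and the fifth term of \eqref{ksplit} yields \eqref{coercive}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\xi:=\varphi_\pi$. This map preserves $\mu$, is supported in $U$, and is smooth away from $o$. Near $o$ it is $z\mapsto-z$. As $\Pi$ is odd, it equals $-\id$ in the chart $\Pi$. Thus $\xi$ is a $C^\infty$-diffeomorphism.

Assume that a classical solution satisfies $\eta_\pi=\xi$, and let $x\in\partial M$. Then $\zeta_x(t)=\eta_t(x)$ is a loop in a boundary circle. The homotopy $\eta_t$ shows that $\xi$ acts on $\pi_1(M,x)$ as conjugation by the class of $\zeta_x$. This action is trivial because $\xi$ is supported in a disc. So the class of $\zeta_x$ is central in a free group of rank two, and hence trivial. The fundamental group of each boundary circle injects into $\pi_1(M)$. Therefore $\zeta_x$ is contractible in $\partial M$. This contradicts Propositions \ref{reduction} and \ref{main}.
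\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
By the theorems of Smale \cite{Sm} and Moser \cite{Mo}, the group of smooth area preserving diffeomorphisms of a disc which are the identity near its boundary is path connected. So $\xi$ is in the identity component. A minimizer of the action is a geodesic. The velocity of a geodesic solves \eqref{euler} and belongs to $C^0([0,1],H^s)\cap C^1([0,1],H^{s-1})$, see \cite{EM}. For $s>2$ it is therefore a classical solution, and Theorem \ref{thm1} applies.
\end{proof}

\section{Domains in $\R^2$}\label{sec4}

In Section \ref{sec3} the flat errors left by Borel's lemma were absorbed in the metric. In this section we keep the Euclidean metric and use the Cauchy--Kovalevskaya theorem instead. The particles then have the same period only up to a finite order.

\subsection{An analytic singular vortex}

\begin{Lemma}\label{analytic}
For any $N\ge9$ there are an odd map $\Pi=(x,y)$ as in Lemma \ref{chart} and functions $\Omega(r)$, $\Gamma(r)$ such that near $0$ the following holds.
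\begin{itemize}
\item[(i)] $dx\wedge dy=dI\wedge d\theta$, and $u=\Omega\partial_\theta$ satisfies $du^\flat=d(\Gamma d\theta)$ for the metric $g=dx^2+dy^2$.
\item[(ii)] $\Omega-1$ and $\Gamma-r^2/2$ are in $S^N$.
\item[(iii)] The images under $\Pi$ of the circles $r=\mathrm{const}>0$ are analytic curves.
\end{itemize}
\end{Lemma}

\begin{proof}
We look for functions $y,q,B$ of two variables $(x,\nu)$. The velocity at the point $(x,y)$ will be $u=(-\nu,q)$. Consider the equations
\begin{equation}\label{forms}
\nu\,dy+q\,dx=d(B^2),\qquad2B\,d(-\nu\,dx+q\,dy)=dx\wedge dy .
\end{equation}
They say that $u$ has stream function $B^2$ and vorticity $1/(2B)$. With subscripts denoting partial derivatives, consider also the Cauchy problem
\begin{equation}\label{CK}
q_\nu=-y_x,\qquad y_\nu=2BJ,\qquad B_\nu=\nu J,\qquad J:=\frac{1+y_x^2}{1-2Bq_x},
\end{equation}
\[
y=0,\quad B=B_0(x),\quad q=2B_0B_0'\qquad\text{at }\nu=0 .
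\]
A solution of this problem satisfies \eqref{forms}. Indeed, $\nu y_\nu=2BB_\nu$, and $q+\nu y_x-2BB_x$ vanishes at $\nu=0$ and has zero $\nu$-derivative. Moreover $d(-\nu\,dx+q\,dy)=J\,dx\wedge d\nu$. Conversely, a formal solution of \eqref{forms} with $y(x,0)=0$, $B(0,0)=0$ and $B\ne0$ solves this Cauchy problem. To see it, differentiate the first equation in \eqref{forms} to get $q_\nu=-y_x$, and insert this into the second.

Lemma \ref{formal} provides such a formal solution, namely $\nu=-\partial_\theta x=\beta+\cdots$, $q=\partial_\theta y$ and $B=r^2/2$. Here $(\alpha,\beta)\mapsto(x,\nu)$ is an odd formal change of coordinates, and $B_0=x^2/2+\cdots$ is an even series. Replace $B_0$ by its Taylor polynomial of a large degree. By the Cauchy--Kovalevskaya theorem the Cauchy problem has an analytic solution near the origin. By uniqueness, $B$ is even and $y,q$ are odd under $(x,\nu)\mapsto(-x,-\nu)$. Its Taylor series agrees with the formal solution to an order which tends to infinity with the degree of truncation.

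As $y_\nu=2BJ>0$ away from the origin, $(x,\nu)\mapsto(x,y)$ is injective and is an analytic diffeomorphism away from the origin. In the $(x,\nu)$-plane, $u$ is the Hamiltonian vector field of $B$ for the symplectic form $J\,dx\wedge d\nu$. So it is analytic there, and its orbits are the closed level curves of $B$.

Truncate also the formal labels, which gives odd polynomial coordinates $(\alpha',\beta')$ with polar coordinates $(r',\theta')$. Then $u-\partial_{\theta'}$ and $B-r'^2/2$ vanish to high order at the origin. Let $2\pi/\Omega$ be the period of an orbit. Let $\theta$ be $\Omega$ times the travel time from the ray $\theta'=0$. Define $I=r^4/4$ and $\Gamma$ as the functions of $B$ which vanish at $B=0$ and satisfy
\[
dI=d(B^2)/\Omega,\qquad d\Gamma=dB/\Omega .
\]
Then $u=\Omega\partial_\theta$, and (i) follows from \eqref{forms}.

The functions $r,\theta,\Omega,\Gamma$ are obtained by quadratures along the level curves of $B$. Hence they are smooth in $(r',\theta')$ up to $r'=0$, and they differ from $r',\theta',1,r'^2/2$ by terms vanishing to high order at $r'=0$. For large degrees of truncation this gives (ii), and it shows that $\Pi$ has the form required in Lemma \ref{chart}. The point reflection commutes with the flow and is an involution without fixed points on each orbit. So it is the map $\theta\mapsto\theta+\pi$, and $\Pi$ is odd. Statement (iii) is clear from the construction.
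\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

Apply Lemma \ref{analytic} with $N>3s$. Let $M=U$ be the image of $\{r\le r_1\}$ under $\Pi$, where $r_1$ is small. With $X=\frac14r\partial_r$, conditions (V1)--(V3) hold by Lemma \ref{chart}.

Let $\xi:=\varphi_\pi$. As $\Pi$ is odd and $\Omega-1\in S^N$, the components of $\xi+\id$ are in $S^N$ as functions of the labels. By Lemma \ref{chart}(ii), $\xi$ is a $C^s$-diffeomorphism. The flow $\varphi_t$, $0\le t\le\pi$, turns $\partial M$ by the angle $\pi\Omega(r_1)\in(0,2\pi)$. Hence for a solution as in the theorem the loops $\zeta_x$, $x\in\partial M$, would be contractible in $\partial M$. By Proposition \ref{reduction} it remains to verify \eqref{coercive}.

The components of $dx^2+dy^2$ in the labels satisfy
\[
g_{\alpha\alpha}-1\in S^4,\qquad g_{\alpha\beta}\in S^4,\qquad g_{\beta\beta}-r^4\in S^8 .
\]
Up to terms in $S^8$, uniformly for $0\le t\le\pi$, the tensor $\varphi_t^*g$ is the pull-back of $g$ by the rotation through the angle $t$. As at the end of the proof of Lemma \ref{inner}, it follows that for small $r_1$
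\[
k_t\ge\tfrac32(1-c_0r^2)\big(d(r\cos(\theta+t))\big)^2+r^4|dz|^2 .
\]
Furthermore $\sigma-\frac32\lambda=\frac32\big(\frac12r^2-\frac14r^4+\gamma(r)\big)d\theta$ with $\gamma\in S^N$. For small $r_1$, Lemma \ref{wirtinger} applies with $b=1$ and $R=r_1$. This gives \eqref{coercive} and completes the proof. \hfill$\Box$

\appendix
\section{Appendix}\label{appA}

Here we prove Lemma \ref{wirtinger}. All constants are absolute, and all integrals with respect to $t$ are over $[0,\pi]$.

Write $z=(\alpha,\beta):=e^{it}Z$. Then $z(\pi)=-z(0)$ and $\mathrm{Re}\,e^{it}\dot Z=\dot\alpha+\beta$. Put
\[
\Psi:=\tfrac b4r^4-\gamma,\qquad f:=\Psi'(r)/r,\qquad Y(\alpha,\beta):=\int_0^\beta f(\alpha,\beta')\,d\beta' .
\]
For small $c_0$ we have $f\ge\frac12br^2$ and $|\nabla^jf|\le Cbr^{2-j}$ for $j\le2$ on $\{0<|z|\le3R\}$.

In the $z$-plane the forms $\frac12r^2d\theta+\beta\,d\alpha$ and $\Psi\,d\theta+Y\,d\alpha$ are closed and invariant under $z\mapsto-z$. They are thus differentials of even functions, and their integrals vanish along any path whose endpoints are opposite. The angular velocity of $z$ exceeds that of $Z$ by one. Hence the integral to be estimated equals
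\begin{equation}\label{A1}
\int\Big(\tfrac12(\dot\alpha^2-\alpha^2)-\tfrac12c_0br^2(\dot\alpha+\beta)^2+\Psi(z)+Y(z)\dot\alpha\Big)dt .
\end{equation}

The Fourier series of $\alpha$ contains only odd frequencies. Let $\alpha_0$ be its part of frequency one, and put $\beta_0:=-\dot\alpha_0$. Then $z_0=(\alpha_0,\beta_0)$ rotates with angular velocity one, and $|z_0|\le2R$. Set
\[
\delta_1:=\alpha-\alpha_0,\qquad\delta_2:=\beta-\beta_0,\qquad\ell^2:=\alpha^2+\beta^2+\beta_0^2\le5R^2 .
\]
Then $\dot\alpha+\beta=\dot\delta_1+\delta_2$. Since $\delta_1$ contains only frequencies $\ge3$,
\begin{equation}\label{A2}
\int\delta_1^2\,dt\le\tfrac19\int\dot\delta_1^2\,dt,\qquad\tfrac12\int(\dot\alpha^2-\alpha^2)\,dt\ge\tfrac49\int\dot\delta_1^2\,dt .
\end{equation}
The second term in \eqref{A1} is bounded in absolute value by $c_0b\ell^2\delta_2^2+c_0bR^2\dot\delta_1^2$.

In the last two terms of \eqref{A1} we first replace $\beta$ by $\beta_0$. As $\partial_\beta\Psi=f\beta$, the original expression exceeds the new one by
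\[
\int_{\beta_0}^\beta f(\alpha,\beta')\,(\beta'-\beta_0+\dot\delta_1)\,d\beta'\ge2c_2b\ell^2\delta_2^2-Cb\ell^2|\delta_2\dot\delta_1|\ge c_2b\ell^2\delta_2^2-CbR^2\dot\delta_1^2 .
\]
Here $c_2>0$, because $\int_0^1\big(\alpha^2+(\beta_0+s\delta_2)^2\big)s\,ds$ is a positive definite quadratic form in $(\alpha,\beta,\beta_0)$.

Next we expand in $\alpha$ around $\alpha_0$. Note that $\frac d{dt}Y(z_0)=(\partial_\alpha\Psi-\beta_0\partial_\alpha Y)(z_0)$. Taylor's formula therefore gives
\[
\Psi(\alpha,\beta_0)+Y(\alpha,\beta_0)\dot\alpha=\Psi(z_0)+Y(z_0)\dot\alpha_0+\frac d{dt}\big(Y(z_0)\delta_1\big)+O(bR^2)(\delta_1^2+\dot\delta_1^2).
\]
The sum of the first two terms on the right is $(\Psi\,d\theta+Y\,d\alpha)(\dot z_0)$, and so its integral is zero. The third term has integral zero because $Y(z_0)\delta_1$ has period $\pi$.

Combining these estimates with \eqref{A2}, we find that \eqref{A1} is at least
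\[
\big(\tfrac49-CbR^2\big)\int\dot\delta_1^2\,dt+(c_2-c_0)\int b\ell^2\delta_2^2\,dt .
\]
As $bR^2\le c_0$, this is nonnegative for small $c_0$. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{A} V. Arnold, \emph{Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits}, Ann. Inst. Fourier 16 (1966), 319--361.

\bibitem{AK} V. Arnold, B. Khesin, \emph{Topological Methods in Hydrodynamics}, Springer, 1998.

\bibitem{BFS} M. Bernot, A. Figalli, F. Santambrogio, \emph{Generalized solutions for the Euler equations in one and two dimensions}, J. Math. Pures Appl. 91 (2009), 137--155.

\bibitem{B89} Y. Brenier, \emph{The least action principle and the related concept of generalized flows for incompressible perfect fluids}, J. Amer. Math. Soc. 2 (1989), 225--255.

\bibitem{B99} Y. Brenier, \emph{Homogeneous hydrostatic flows with convex velocity profiles}, Nonlinearity 12 (1999), 495--512.

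\bibitem{DHM} T. Drivas, P. Heslin, G. Misio{\l}ek, \emph{Distance geometry and a hydrodynamical Hopf--Rinow criterion}, arXiv:2610.03926.

\bibitem{DMSY} T. Drivas, G. Misio{\l}ek, B. Shi, T. Yoneda, \emph{Conjugate and cut points in ideal fluid motion}, Ann. Math. Qu\'ebec 46 (2022), 207--225.

\bibitem{EM} D. Ebin, J. Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. 92 (1970), 102--163.

\bibitem{EMP} D. Ebin, G. Misio{\l}ek, S. Preston, \emph{Singularities of the exponential map on the volume-preserving diffeomorphism group}, Geom. Funct. Anal. 16 (2006), 850--868.

\bibitem{ER} Y. Eliashberg, T. Ratiu, \emph{The diameter of the symplectomorphism group is infinite}, Invent. Math. 103 (1991), 327--340.

\bibitem{IKT} H. Inci, T. Kappeler, P. Topalov, \emph{On the regularity of the composition of diffeomorphisms}, Mem. Amer. Math. Soc. 226 (2013), no. 1062.

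\bibitem{KMS} B. Khesin, G. Misio{\l}ek, A. Shnirelman, \emph{Geometric hydrodynamics in open problems}, Arch. Ration. Mech. Anal. 247 (2023), no. 15.

\bibitem{KS} R. Knops, C. Stuart, \emph{Quasiconvexity and uniqueness of equilibrium solutions in nonlinear elasticity}, Arch. Ration. Mech. Anal. 86 (1984), 233--249.

\bibitem{Mo} J. Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. 120 (1965), 286--294.

\bibitem{P} S. Pohozaev, \emph{Eigenfunctions of the equation $\Delta u+\lambda f(u)=0$}, Soviet Math. Dokl. 6 (1965), 1408--1411.

\bibitem{S85} A. Shnirelman, \emph{On the geometry of the group of diffeomorphisms and the dynamics of an ideal incompressible fluid}, Mat. Sb. 128 (1985), 82--109.

\bibitem{S05} A. Shnirelman, \emph{Microglobal analysis of the Euler equations}, J. Math. Fluid Mech. 7 (2005), S387--S396.

\bibitem{Sm} S. Smale, \emph{Diffeomorphisms of the 2-sphere}, Proc. Amer. Math. Soc. 10 (1959), 621--626.

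\bibitem{Z} V. Zakharov, \emph{Benney equations and quasiclassical approximation in the method of the inverse problem}, Funct. Anal. Appl. 14 (1980), 89--98.

\end{thebibliography}

\end{document}
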